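\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[The periodic law for heavy atoms]{The periodic law for heavy atoms in reduced Hartree-Fock and Dirac-Fock theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic periodic law in reduced Hartree-Fock theory, and in reduced Dirac-Fock theory for every $\alpha Z<1$. As $Z\to\infty$, the outer density of a neutral atom with a given number of valence electrons converges to a limit which depends only on this number, on the parity of the period and on $\alpha Z$. We also show that self-consistency allows only four values for the phase of an infinite atom at its nucleus.
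\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lithium, sodium and cesium have very different numbers of electrons but almost the same chemistry. This is the periodic law. Its natural mathematical form is asymptotic. When the nuclear charge $Z$ tends to infinity along a column of the periodic table, the part of the atom lying at a distance of order one from the nucleus should converge, and the limit should depend on the column.

The rigorous theory of heavy atoms is mostly about shorter distances. Thomas-Fermi theory gives the density at the scale $Z^{-1/3}$ and the leading term $Z^{7/3}$ of the energy~\cite{LieSim,Lieb}. The electrons at the scale $Z^{-1}$ produce the Scott correction, of order $Z^2$, and the non-relativistic expansion is known up to the order $Z^{5/3}$~\cite{FefSec}. We refer to~\cite{FMS} for a review. The innermost electrons are relativistic when $\kappa=\alpha Z$ is not small. Their energy was computed by Handrek and Siedentop for projected Dirac operators~\cite{HanSie}, and by Fournais, Lewin and Triay in reduced Dirac-Fock theory, where the projection is self-consistent~\cite{FLT}. Their density was studied in~\cite{MerSie}. None of these results sees the valence electrons, whose energy is of order one.

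At the scale of the valence electrons, the known results are bounds. Solovej proved that the radius and the ionization energy stay bounded in reduced and in full Hartree-Fock theory~\cite{Sol91,Sol03}. Such bounds, and the asymptotics of the radius beyond which a large number of electrons remain, were recently announced for the Schr\"odinger equation~\cite{OA1,OA2}. Solovej has proposed that the atom itself should converge along suitable sequences of charges, to a periodic family of \emph{infinite atoms}, see~\cite{Sol16,BjeSol}. The closest result to ours is due to Bjerg and Solovej~\cite{BjeSol}, who proved this for the linear operator $-\Delta-\Phi^{\rm TF}_Z$ with the Thomas-Fermi potential. This operator converges if and only if $DZ^{1/3}$ converges modulo 1, for an explicit constant $D$. The limits form a circle of self-adjoint extensions of $-\Delta-b^2|x|^{-4}$, indexed by a phase $\tau$ at the origin. To our knowledge, no convergence result was known in a model where the potential is generated by the electrons themselves.

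In this paper we prove the periodic law in the self-consistent model of~\cite{FLT}, for all $\kappa<1$, and in its non-relativistic version. We identify the closed cores and show that an atom with $Q$ electrons outside of such a core has a limit. Each of these limits comes back every second period. Relativistic effects survive in the limit, as a spin-orbit splitting of order one, although the speed of light tends to infinity.

Self-consistency changes the picture of~\cite{BjeSol}: the phase $\tau$ can only take \emph{four} values. The reason is that the zero-energy orbits of the potential $-r^{-4}$ all have the same shape, so that many shells cross the Fermi level together. This degeneracy was analyzed by Englert and Schwinger in their study of energy oscillations~\cite{EngSch}. It creates a charge of order $r^{-2}$ at the distance $r$, which shifts the phase by an amount of order one on every dyadic scale. The phase therefore obeys a nonlinear evolution equation in $\log r$, and we show that it must start from an equilibrium. Two equilibria correspond to closed cores. In the other two, a whole line of shells is pinned at the Fermi level, a situation reminiscent of the flat bands of~\cite{KhoSha}.

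The next section contains the model and our two theorems. In Section~\ref{sec:limit} we construct the infinite atoms and in Section~\ref{sec:Weyl} we compute the second term in the Weyl law for their density. The last three sections contain the analysis of the phase, a uniqueness result, and the proof of the periodic law.

\section{Main results}

\subsection{Reduced Dirac-Fock atoms}

We use units in which $\hbar=e=2m=1$. We fix $0\leq\kappa<1$ once and for all. For a nuclear charge $Z>0$, which need not be an integer, the speed of light is $c=Z/\kappa$. Given a radial potential $0\leq\Phi\leq Z/|x|$, let
$$D_\Phi=-ic\,\boldsymbol\alpha\cdot\nabla+\frac{c^2}{2}(\beta-1)-\Phi$$
be the distinguished Dirac operator on $L^2(\R^3,\C^4)$. For $\kappa=0$ we set $c=\infty$ and $D_\Phi=-\Delta-\Phi$ on $L^2(\R^3,\C^2)$. The eigenvalues in $(-c^2,0)$ are bounded below by those of $D_{Z/|x|}$, hence are larger than $-c^2/2$~\cite{DES}.

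The operator splits into channels $k\in\Z\setminus\{0\}$, of multiplicity $2|k|$ and of orbital momentum $\ell\geq0$ given by $\ell(\ell+1)=k(k+1)$. In each channel the eigenvalue equation is
\begin{equation}
u'+\frac kr u=Wg,\qquad -g'+\frac krg=(E+\Phi)u,\qquad W=1+\frac{E+\Phi}{c^2},
\label{eq:radial}
\end{equation}
and the squared norm is $\int_0^\infty(u^2+c^{-2}g^2)$. The $n$th eigenspace in the channel $k$ is the \emph{shell} $(n,k)$. Its function $u$ has $n-1$ nodes.

An \emph{atom} of charge $Z$ is a density matrix $\gamma$ which gives the same occupation $f_{n,k}\in[0,1]$ to all the states of a shell, and which solves
\begin{equation}
\boxed{\begin{gathered}\1(-c^2/2<D_\Phi<\mu)\leq\gamma\leq\1(-c^2/2<D_\Phi\leq\mu),\\
\Phi=\frac Z{|x|}-\rho_\gamma\ast\frac1{|x|},\qquad \tr\gamma=Z\end{gathered}}
\label{eq:SCF}
\end{equation}
for some $\mu\leq0$. We write $N_k=\sum_nf_{n,k}$. For $\kappa=0$, these are the spherically averaged reduced Hartree-Fock minimizers, and $\rho_\gamma$ is unique~\cite{Sol91}. For $\kappa>0$, \eqref{eq:SCF} is the ground state equation of~\cite{FLT} for radial states, with fractional occupation of the Fermi level as in~\cite{Sere}. Our results apply to all its solutions. Their existence for every $Z$ follows from the fixed point argument in Section~\ref{sec:periodic}.

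Let $\Phi_Z^{\rm TF}$ be the neutral Thomas-Fermi potential, which solves $\Delta\Phi=\frac4{3\pi}\Phi^{3/2}$ away from the origin. We will meet the constants
$$b=9\pi,\qquad D=\frac1\pi\int_0^\infty\sqrt{\Phi^{\rm TF}_1(r)}\,dr,\qquad \delta_k=|k|-\sqrt{k^2-\kappa^2}.$$

\subsection{Infinite atoms}

Our first result describes all the possible limits.

\begin{theorem}[Infinite atoms and quantization of their phase]\label{thm:phase}
Every sequence of atoms with $Z\to\infty$ has a subsequence along which the potentials converge in $C^1_{\rm loc}(0,\infty)$ and the densities converge in $L^1(|x|>r)$ for all $r>0$. The limiting potential satisfies
$$\Phi(r)=\frac{b^2}{r^4}+o(r^{-3})\qquad\text{as }r\to0.$$
In each channel, the negative eigenvalues converge locally to those of
$$H_k=-\frac{d^2}{dr^2}+\frac{\ell(\ell+1)}{r^2}-\Phi$$
on $L^2(0,\infty)$, with the boundary condition defined by the solutions which behave like
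\begin{equation}
r\sin\big(\pi\tau+\pi\delta_k-b/r\big)+o(r)
\label{eq:bc}
\end{equation}
at the origin. The phase $\tau$ does not depend on $k$, and
$$\boxed{\tau\in\Big\{0,\ \frac14,\ \frac12,\ \frac34\Big\}.}$$
All four values occur.
\end{theorem}

We call such a limit $(\Phi,\tau)$ an \emph{infinite atom}. We say that it has a \emph{closed core} if $\tau\in\{1/4,3/4\}$, and that it is \emph{pinned} otherwise. The proof explains these names. For large $\ell$, the Fermi level of an atom with a closed core lies halfway between two consecutive lines of shells $2n+3\ell={\rm const}$. In a pinned atom it lies on such a line, which is half filled on average.

\begin{remark}[Relativistic effects]
The channels $k=\ell$ and $k=-\ell-1$ have the same differential expression. For $\kappa>0$ and $\ell\geq1$ their boundary conditions differ, so that their eigenvalues are distinct and interlace. The outer shells of an infinite atom thus have a spin-orbit splitting of order one, inherited from the region $r\sim1/Z$.
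\end{remark}

\subsection{The periodic law}

The $j$th closed core consists of all the shells with
$$\boxed{2n+3\ell\leq j.}$$
Let $N_k^j$ be the number of these shells in the channel $k$. We count the valence electrons of an atom, among the angular momenta $\ell\leq L$, by
$$Q_{j,L}(\gamma)=\sum_{k:\ \ell\leq L}2|k|\,\big(N_k-N_k^j\big).$$
Negative values correspond to holes. The cut-off $L$ discards the shells of large angular momentum, which lie deep inside of the atom.

\begin{theorem}[Periodic law]\label{thm:periodic}
For $\epsilon\in\{0,1\}$ and $Q\in\R$, there is an infinite atom $\Phi_{\epsilon,Q}$ with phase $\tau=1/4+\epsilon/2$, such that the following holds for every sufficiently large $L$, depending on $Q$.
\begin{enumerate}
\item[(i)] Let $\gamma_j$ be atoms, indexed by any sequence $j\to\infty$ with $j\equiv\epsilon$ modulo $2$. If $Q_{j,L}(\gamma_j)\to Q$, then the whole sequence converges to $\Phi_{\epsilon,Q}$, in the sense of Theorem~\ref{thm:phase}.
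\item[(ii)] There is such a sequence containing every large $j\equiv\epsilon$. Its charges satisfy
$$Z_j\sim\Big(\frac{j}{2D}\Big)^3.$$
\item[(iii)] The map $Q\mapsto\Phi_{\epsilon,Q}$ is one-to-one, and every infinite atom with a closed core belongs to one of the two families.
\end{enumerate}
\end{theorem}

The limits $\Phi_{\epsilon,Q}$ are the columns of the periodic table. In particular, the outer density has no limit when $Z\to\infty$ through all values.

\begin{remark}[What is not proved]
Theorem~\ref{thm:phase} and parts (i) and (iii) apply in particular to integer charges, but the charges constructed in (ii) are real numbers. We obtain pinned atoms as limits of $\Phi_{\epsilon,Q}$ when $Q\to\pm\infty$, and we do not prove that they are unique. For $\kappa>0$ we work with the equation~\eqref{eq:SCF} and do not discuss the minimization principle of~\cite{FLT}. The exchange term is absent, as in~\cite{FLT}.
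\end{remark}

In the proofs, $C$ and $c_0$ are positive constants which may depend on $\kappa$ and change from line to line.

\section{Screening and passage to the limit}\label{sec:limit}

Let $\nu(r)=\int_{|x|>r}\rho_\gamma$. By Newton's theorem $r\Phi(r)=\int(1-r/|x|)_+\rho_\gamma$. This function is convex and decreases from $Z$ to $0$, and
\begin{equation}
-r^2\Phi'(r)=\nu(r),\qquad \tfrac12\nu(2r)\leq r\Phi(r)\leq\nu(r).
\label{eq:Newton}
\end{equation}
Comparison with the hydrogenic levels gives $\mu\geq-CZ^{4/3}$. We also have
\begin{equation}
\|(-\Delta)^{1/4}\gamma\|^2\leq CZ.
\label{eq:core}
\end{equation}
For $\kappa=0$ this follows from the bound $\|\nabla\psi\|\leq CZ\|\psi\|$ on the range of $\gamma$. For $\kappa>0$, rescale so that the free Dirac operator $D_0$ has unit mass. The equality $\||x|^{-1/2}D_0^{-1}|x|^{-1/2}\|=1$ and Nenciu's resolvent formula, both recalled in~\cite[Sec.~3]{FLT}, give $\||D_0|^{1/2}(D_0-\Phi)^{-1}\|\leq C$ whenever $0\leq\Phi\leq\kappa/|x|$. This implies~\eqref{eq:core}.

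\begin{lemma}[Local bounds]\label{lem:local}
Let $\psi_n$ be orthonormal eigenfunctions of $D_\Phi$, with eigenvalues $E_n\in(-c^2/2,\mu]$ and upper components $u_n$. If $\Phi+\mu\leq d^{-2}\leq c^2$ on the ball $B(x,2d)$, then
$$\sum_n\int_{B(x,d)}\Big(|\psi_n|^2+d^2|\nabla u_n|^2+d^2(\mu-E_n)|u_n|^2\Big)\leq C.$$
\end{lemma}

\begin{proof}
The lower component of an eigenfunction is $-i(cW)^{-1}\sigma\cdot\nabla u$, and for a real cut-off function $\chi$ we have
\begin{equation}
\int\frac{|\sigma\cdot\nabla(\chi u)|^2}{W}-\int(E+\Phi)\chi^2|u|^2=\int\frac{|\nabla\chi|^2|u|^2}{W}.
\label{eq:IMS}
\end{equation}
Here $1/2\leq W\leq2$. We may assume that $d=1$ and that the family is finite. Let $F(s)=\sum_n\int_{B(x,s)}|u_n|^2$. Bessel's inequality gives $\sum_n|\widehat{\chi u_n}|^2\leq C$. Using this for momenta below $M$, and~\eqref{eq:IMS} above $M$, we get
$$F(s)\leq CM^3+CM^{-2}(s'-s)^{-2}F(s'),\qquad 1\leq s<s'\leq2.$$
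If $M$ is a large multiple of $(s'-s)^{-1}$, the last term is at most $F(s')/2$, and the usual iteration gives $F(3/2)\leq C$. The lemma follows from~\eqref{eq:IMS}.
\end{proof}

We deduce a local Weyl law. Suppose that along a sequence of atoms $cd\to\infty$ and $d^2(\Phi+\mu)(x+d\,\cdot)$ converges locally uniformly to a constant $U_0$. Then
\begin{equation}
d^3\rho_\gamma(x+d\,\cdot)\rightharpoonup (U_0)_+^{3/2}/(3\pi^2).
\label{eq:localTF}
\end{equation}
Indeed, testing on spinors $(\varphi,-i(cd)^{-1}\sigma\cdot\nabla\varphi)$ with $\varphi\in C_c^\infty$ shows that the rescaled resolvents converge strongly, on upper components, to that of $-\Delta-U_0$. The upper block of $\gamma$ therefore converges strongly to $\1(-\Delta<U_0)$. By Lemma~\ref{lem:local} the local traces converge and the lower block is negligible.

\begin{proposition}[Universal screening]\label{prop:screening}
For all atoms with $Z$ large enough,
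\begin{equation}
|\mu|\leq C,\qquad \Phi\leq C(r^{-4}+r^{-2}),\qquad \nu\leq C(r^{-3}+r^{-1}).
\label{eq:apriori}
\end{equation}
Moreover $\Phi(r)/\Phi^{\rm TF}_Z(r)\to1$ when $Z\to\infty$ and $r\to0$, at any relative rate.
\end{proposition}

Estimates of this kind go back to~\cite{Sol91,Sol03}. We give a short compactness proof which covers the Dirac case. Its first step is a doubling argument as in~\cite{PQS}.

\begin{proof}
Let $U=\Phi+\mu$ and $\Lambda=\min(U_+^{1/4},U_+^{1/2})$. We claim that $r\Lambda(r)\leq C$, that is, $U\leq C(r^{-4}+r^{-2})$. Otherwise $r_i\Lambda(r_i)\to\infty$ along a sequence, and $r_i\gg Z^{-1/3}$ since $U\leq Z/r$. Let $y_i$ maximize $(r-r_i/2)\Lambda(r)$ on $[r_i/2,r_i]$ and let $l=1/\Lambda(y_i)$. Then $U(y_i+ls)/U(y_i)\to1$ locally uniformly in $s$. For $s\leq0$ this follows from maximality and monotonicity, and for $s\geq0$ from the convexity of $rU$. We have $l\geq d:=U(y_i)^{-1/2}$. By~\eqref{eq:localTF} and $\Delta U=4\pi\rho_\gamma$, the local averages of $l^2\Delta U/U$ are at least $c_0l^2U^{1/2}\geq c_0$. This is a contradiction.

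Consider next a scale $l\to0$ with $l\geq Z^{-1/3}$ and $l^4\mu\to\mu_*$ finite. By the claim and~\eqref{eq:localTF} with $d=l^2$, a subsequence of $l^4\Phi(l\,\cdot)$ converges to a solution of
$$\Delta\Phi_*=\frac4{3\pi}(\Phi_*+\mu_*)_+^{3/2}\qquad\text{on }\R^3\setminus\{0\}.$$
Applying~\eqref{eq:IMS} outside of a ball gives
\begin{equation}
\nu(2r)\leq C|\mu|^{-1}r^{-2}\nu(r)\qquad\text{if }\Phi(r)\leq|\mu|/2.
\label{eq:Agmon}
\end{equation}
If $\mu_*<0$, then~\eqref{eq:Agmon} shows that $\Phi_*$ vanishes for large $r$. Hence $\Phi_*\equiv0$, by uniqueness for the radial Cauchy problem.

Take first $l=Z^{-1/3}$. By~\eqref{eq:core} and Bessel's inequality, the ball of radius $R/Z$ contains at most $CR^3M^3+CZ/M$ electrons, for any $M$. This is $o(Z)$. With Lemma~\ref{lem:local}, the ball of radius $\eps l$ contains at most $C\eps^{3/2}Z+o(Z)$ electrons. Thus $r\Phi_*\to1$ at the origin, so that $\mu_*=0$ and $\Phi_*=\Phi_1^{\rm TF}$.

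Now fix $0<\eta<\inf_{r\geq1}r^4\Phi^{\rm TF}_1$, which is less than $b^2$. Let $l$ be the first radius above $Z^{-1/3}$ at which $r^4\Phi\leq\eta$ or $r^4|\mu|\geq1$. We have just seen that $lZ^{1/3}\to\infty$. If $l\to0$, then $\Phi_*\geq\eta r^{-4}$ on $(0,1]$, hence $\mu_*=0$ and $\Phi_*\leq Cr^{-4}$. The only such solution is Sommerfeld's solution $b^2r^{-4}$, see~\cite{Lieb}. This contradicts the definition of $l$. So $l$ stays away from $0$. This bounds $\mu$, and shows that the limit is $b^2r^{-4}$ at every scale between $Z^{-1/3}$ and $1$. The convergence of $\Phi/\Phi_Z^{\rm TF}$ follows.

The claim and~\eqref{eq:Newton} give~\eqref{eq:apriori} for $r\leq R|\mu|^{-1/2}$, with any fixed $R$. If $R$ is large, then~\eqref{eq:Agmon} gives $\nu(2r)\leq\nu(r)/2$ for all larger $r$.
\end{proof}

We fix a small radius $r_0$. For $r\leq r_0$, we write the solution of~\eqref{eq:radial} which is regular at the origin as
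$$u=A\Big(\frac{W}{E+\Phi}\Big)^{1/4}\sin\vartheta_k,\qquad g=A\Big(\frac{E+\Phi}{W}\Big)^{1/4}\cos\vartheta_k,$$
where $\vartheta_k$ is chosen so that $\lfloor\vartheta_k/\pi\rfloor$ counts the nodes of $u$ in $(0,r)$.

\begin{proposition}[Passage to the limit]\label{prop:limit}
To each atom one can attach a number $\vartheta_*=\pi DZ^{1/3}(1+o(1))$, with $N_k=\vartheta_*/\pi+O_k(1)$ and with the following property. Consider atoms with $Z_i\to\infty$, and integers $m_i$ such that $\vartheta_*-\pi m_i$ is bounded. Along a subsequence, $\mu$, $\vartheta_*-\pi m_i$ and all the $N_k-m_i$ converge, and we keep the same names for their limits. The potentials, densities and eigenvalues converge as in Theorem~\ref{thm:phase}, the boundary condition of $H_k$ being
\begin{equation}
\vartheta_k(r)=\vartheta_*-\int_r^{r_0}\sqrt\Phi-\pi\ell+\pi\delta_k+O_k(r).
\label{eq:angle}
\end{equation}
The eigenvalues of $H_k$ inherit the labels $n-m_i\in\Z$. The limiting state $\gamma_k$ fills those with label at most $N_k$, puts the fractional part of $N_k$ in the next one, and satisfies $\1(H_k<\mu)\leq\gamma_k\leq\1(H_k\leq\mu)$.
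\end{proposition}

\begin{proof}
Let $E$ be bounded and $P=\sqrt{W(E+\Phi)}$. Then
$$\vartheta_k'=P-B\sin2\vartheta_k,\qquad(\log A)'=B\cos2\vartheta_k,\qquad B=\frac kr+\frac14\Big(\log\frac W{E+\Phi}\Big)'.$$
On $(0,r_0]$, $\Phi$ is comparable to $\min(Z/r,r^{-4})$. By convexity, $|\Phi'(r)|$ and $\int_r^{2r}|\Phi''|$ are bounded by $C\Phi/r$. One integration by parts then shows that $\log A$ and $\vartheta_k-\int P$ vary by at most $C_k((Zr_1)^{-1/2}+r_2)$ on any interval $[r_1,r_2]\subset[1/Z,r_0]$.

In the variable $s=Zr$, we have $r\Phi/Z\to1$ uniformly on bounded sets. The regular solution thus converges to that of the Coulomb problem at zero energy,
$$su'=-ku+(s+\kappa^2)\tilde g,\qquad s\tilde g'=k\tilde g-u,\qquad \tilde g=g/Z.$$
Here $\tilde g$ is a multiple of the Bessel function $J_{2\sqrt{k^2-\kappa^2}}(2\sqrt s)$. For large $s$ this gives
$$\vartheta_k=2\sqrt s-\pi/4-\pi\ell+\pi\delta_k+o(1).$$
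The multiple of $\pi$ is found at $\kappa=0$, where $u=\sqrt s\,J_{2\ell+1}(2\sqrt s)$, and then by continuity in $\kappa$. We set $\vartheta_*=2\sqrt R-\pi/4+\int_{R/Z}^{r_0}P$, with $E=0$ and with $R\to\infty$ slowly. Changing $E$ modifies $\int_0^rP$ by $O(r^3)+o(1)$. So~\eqref{eq:angle} holds up to $o(1)$, for all bounded $E$.

The bound on $A$ shows that normalized eigenfunctions with bounded $E$ have mass $O_k(r^3)+o(1)$ in $(0,r)$. By~\eqref{eq:apriori}, the occupied shells with $E\geq\mu-1$ are therefore bounded in number. At the energy $\mu-1$ there are boundedly many nodes beyond $r_0$. Hence $N_k=\vartheta_*/\pi+O_k(1)$.

Along a subsequence, $\Phi$ converges in $C^1_{\rm loc}$ by Lemma~\ref{lem:local}, and the regular solutions converge for all $E$. Negative eigenvalues thus converge, with their labels and eigenfunctions. An occupied eigenfunction loses no mass at the origin, as we have seen, nor at infinity since $\nu\leq C/r$. This also covers the eigenvalues which tend to $0$. Finally, very negative energies and large values of $|k|$ contribute little to the local density, by Lemma~\ref{lem:local}.
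\end{proof}

Let $\cM$ be the set of all these labelled limits. It is closed, by a diagonal argument. \emph{All the estimates of the next two sections are uniform on $\cM$.} An element of $\cM$ satisfies~\eqref{eq:Newton} and~\eqref{eq:apriori}, with $\nu=\sum_k2|k|\nu_k$ and $\nu_k(r)=\tr\1_{(r,\infty)}\gamma_k$. Proposition~\ref{prop:screening}, convexity and Lemma~\ref{lem:local} give
\begin{equation}
r^4\Phi\to b^2,\qquad r^5\Phi'\to-4b^2,\qquad|\Phi''|\leq Cr^{-6}\qquad\text{as }r\to0.
\label{eq:Sommerfeld}
\end{equation}
For the last bound we used the one-dimensional Sobolev inequality to estimate the radial density pointwise.

\section{A two-term Weyl law}\label{sec:Weyl}

Let $\lambda=\ell+1/2$ and $p=(\Phi-\lambda^2/r^2)_+^{1/2}$. For $\lambda\geq\lambda_0$ large there is a unique turning point $r_\lambda\sim b/\lambda$. We define
$$S(r)=\int_r^{r_\lambda}p,\qquad T(r)=\int_r^{r_\lambda}\frac{1}{2p},\qquad\theta_k=\frac14+\frac1\pi\lim_{r\to0}\big(\vartheta_k(r)+S(r)\big).$$
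Note that $T(0)$ is of order $\lambda^{-3}$. Let $f_-$ and $f_+$ be the solutions of $(H_k-z)f=0$ which satisfy the boundary condition at $0$ and at infinity, respectively. If $\Re z\leq0$, then $(|f_+|^2)''\geq2(\ell(\ell+1)r^{-2}-\Phi)|f_+|^2$, and hence
\begin{equation}
|f_+(r)|\leq(r_1/r)^{c_0\lambda\sqrt\eps}|f_+(r_1)|\quad\text{for }r\geq r_1\geq(1+\eps)r_\lambda,\quad\lambda^{-1/2}\leq\eps\leq1.
\label{eq:decay}
\end{equation}

\begin{lemma}[WKB approximation]\label{lem:WKB}
Let $-\lambda^{3+1/20}\leq\Re z\leq0$ and $|\Im z|\leq M\lambda^3$, with $M$ fixed. Let $S_+=\pi/4+S+zT$. After normalization, we have for $r\leq(1-\lambda^{-1/2})r_\lambda$
$$\sqrt p\,f_+=\sin S_++O(\lambda^{-1/5}),\qquad\sqrt p\,f_-=\sin\big(\pi\theta_k+zT(0)-S_+\big)+O(\lambda^{-1/5}),$$
with the corresponding formulas for $f_\pm'/\sqrt p$. The integral of $|f_+|^2$ over the remaining values of $r$ is $O(\lambda^{-1/4}T(0))$.
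\end{lemma}

\begin{proof}
In the variable $x=r/r_\lambda$, this is a semiclassical problem with parameter $1/\lambda$ and a simple turning point. By~\eqref{eq:Sommerfeld}, the Liouville-Green approximation~\cite[Ch.~6]{Olver} holds on $0<x\leq2$ with relative error $O(\lambda^{-1}|1-x|^{-3/2})$. Linearizing its phase in $z$ costs less than $\lambda^{-1/2}$ when $|1-x|\geq\lambda^{-1/2}$. On $|1-x|\leq\lambda^{-1/2}$ we compare with Airy's equation. The neglected potential is $O(\lambda^{-1+1/20})$, which gives a relative error $O(\lambda^{1/20-1/4})$. The growing solution is excluded by~\eqref{eq:decay}.
\end{proof}

For real $E$ in this range we draw three conclusions, each with an error $O(\lambda^{-1/5})$.
\begin{enumerate}
\item[(a)] The last eigenvalue of $H_k$ below $E$ has the label $\lfloor\theta_k+ET(0)/\pi+\text{error}\rfloor$.
\item[(b)] The Dirichlet operator on $(r,\infty)$ has $\lfloor S_+(r)/\pi+\text{error}\rfloor$ eigenvalues below $E$.
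\item[(c)] A normalized eigenfunction has mass $T(r)/T(0)+\text{error}$ in $(r,\infty)$.
\end{enumerate}
By (a), $N_k$ lies between the two integers $\lfloor\theta_k\pm C\lambda^{-1/5}\rfloor$. In particular, the following quantity is bounded:
$$e_k:=N_k-\theta_k+\tfrac12.$$
From now on $a$ is a small positive exponent, which may decrease from line to line.

\begin{proposition}[Shell correction to the Weyl law]\label{prop:Weyl}
As $r\to0$,
\begin{equation}
\nu(r)=\frac4{3\pi}\int_r^{r_0}y^2\Phi^{3/2}\,dy+\sum_{k:\ \lambda\geq\lambda_0,\ r_\lambda>r}2|k|\,e_k\frac{T(r)}{T(0)}+O(r^{-2+a}).
\label{eq:Weyl}
\end{equation}
\end{proposition}

\begin{proof}
The idea is to decouple $H_k$ by Dirichlet conditions. Let $H^D$ be $H_k$ with such a condition at one or two points. The difference of the resolvents has rank at most two, hence trace norm at most $4/|\Im z|$. Let $\chi$ be a smooth bump function adapted to an interval of length $s$. It has an almost analytic extension, supported in a square of size $s$, with $|\bar\partial\tilde\chi|\leq C_M|\Im z|^Ms^{-M-1}$. The Helffer-Sj\"ostrand formula gives
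\begin{equation}
\|\chi(H_k)-\chi(H^D)\|_{\mathfrak S^1}\leq C.
\label{eq:bump}
\end{equation}
Energies below $-r^{-10}$ play no role. The Dirichlet operators to the right of $r$ have no spectrum there. For $H_k$, Lemma~\ref{lem:local} and~\eqref{eq:IMS} give $\sum_n(\mu-E_n)\int_r^\infty u_n^2\leq Cr^{-7}$, so these energies contribute $O(r^3)$ to $\nu_k(r)$.

\subsubsection*{$\bullet$ A rough estimate}
For all channels with $\lambda\leq C/r$ we claim that
\begin{equation}
\nu_k(r)=\frac1\pi\int_r^{r_0}p+O(|\log r|).
\label{eq:rough}
\end{equation}
Put Dirichlet conditions at $r$ and $r_0$, and recall that $\nu_k(r_0)\leq C$. We bound $\gamma_k$ above and below by smooth step functions of $H_k$, with a transition of width one. Above $-r^{-10}$, each is a sum of $O(|\log r|)$ dyadic bumps. By~\eqref{eq:bump} it suffices to count the Dirichlet eigenvalues on $(r,r_0)$ below a bounded energy $E$. In the variable $\log r$, the squared momentum is $\varkappa^2=r^2(\Phi+E)-\lambda^2$, which is monotone. Where $\varkappa\geq1$, the modified Pr\"ufer angle differs from $\int\varkappa$ by at most half of the variation of $\log\varkappa$. The region $0\leq\varkappa^2\leq1$ has bounded length, and the forbidden region contains at most one node. This proves~\eqref{eq:rough}.

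\subsubsection*{$\bullet$ A precise estimate}
Let $a_0=10^{-3}$. For $\lambda^{-a_0}\leq r/r_\lambda\leq1-\lambda^{-a_0}$ we claim that
\begin{equation}
\nu_k(r)=\frac{S(r)}\pi+e_k\frac{T(r)}{T(0)}+O(\lambda^{-a}).
\label{eq:precise}
\end{equation}
Let $\delta=\frac12\lambda^{3+1/20}$. Let $F$ be a smooth step function adapted to this scale, equal to $1$ below $-2\delta$ and to $0$ above $-\delta$, and let $\bar E=-\int EF'(E)\,dE$. We write $\1_+=\1_{(r,\infty)}$ and denote by $H^D_+$ the Dirichlet operator on $(r,\infty)$. The operator $\gamma_k-F(H_k)$ involves $O(\lambda^{1/20})$ eigenfunctions. An integer part, averaged over many periods, equals its argument minus $1/2$. Thus (a), (b) and (c) give
\begin{align*}
\tr\1_+\big(\gamma_k-F(H_k)\big)&=\frac{T(r)}{T(0)}\Big(e_k-\frac{\bar ET(0)}\pi\Big)+O(\lambda^{-a}),\\
\tr F(H^D_+)&=\frac{S(r)+\bar ET(r)}\pi-\frac14+O(\lambda^{-a}).
\end{align*}
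It remains to prove that
\begin{equation}
\tr\1_+F(H_k)-\tr F(H^D_+)=\tfrac14+O(\lambda^{-a}).
\label{eq:quarter}
\end{equation}
Let $m_\pm(z)=\pm f_\pm'(r)/f_\pm(r)$ be the Weyl functions, and let $V=\ell(\ell+1)r^{-2}-\Phi$. Krein's formula reads
$$\tr\1_+\big((H_k-z)^{-1}-(H^D_+-z)^{-1}\big)=-\frac{\partial_zm_+}{m_++m_-}.$$
We split $F$ into $O(\log\lambda)$ dyadic bumps. In the Helffer-Sj\"ostrand formula, the region $|\Im z|\leq\lambda^{-1/40}|\Re z|$ contributes $O(\lambda^{-\infty})$. Consider $z$ in the rest of the upper half plane, with $\Re z\leq-\delta/2$, and set $p_z=\sqrt{z-V}$. On an interval of length $c_0\lambda^{-a_0}r$ on either side of $r$, we have
$$|p_z|^2\geq c_0\lambda^{4-a_0-1/40},\qquad\int\Im p_z\geq c_0\lambda^{1/40-4a_0}.$$
There are therefore two solutions $p_z^{-1/2}e^{\pm i\int p_z}(1+O(\lambda^{-1/2}))$ on this interval. Since $\Im z\int_r^\infty|f_+|^2\leq|f_+f_+'|(r)$, the coefficient of the growing one in $f_+$ is exponentially small. The same is true for $f_-$. Hence $m_\pm=ip_z(r)(1+O(\lambda^{-1/2}))$, and Cauchy's estimate gives
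$$-\frac{\partial_zm_+}{m_++m_-}=\frac1{4(V(r)-z)}+O\Big(\frac{\lambda^{-1/2}}{\Im z}\Big).$$
The left side of~\eqref{eq:quarter} is thus $F(V(r))/4+O(\lambda^{-1/2}\log\lambda)$. As $F(V(r))=1$, this proves~\eqref{eq:quarter} and~\eqref{eq:precise}.

\subsubsection*{$\bullet$ Summation}
The channels with $r\geq(1+\lambda^{-a_0})r_\lambda$ are negligible by~\eqref{eq:decay}. The other channels not covered by~\eqref{eq:precise} have total multiplicity $O(r^{-2+a})$, and for them we use~\eqref{eq:rough}. Each $\ell$ has multiplicity $4\lambda$, and
$$\sum_\ell4\lambda(X-\lambda^2)_+^{1/2}=\tfrac43X^{3/2}+O(X^{3/4}).$$
Taking $X=y^2\Phi(y)$ we obtain~\eqref{eq:Weyl}.
\end{proof}

\section{Proof of Theorem~\ref{thm:phase}}\label{sec:phase}

\subsection{An evolution equation for the phase}

Let $w=\Phi-b^2r^{-4}=o(r^{-4})$. Since $2b/\pi=18$, \eqref{eq:Newton} and~\eqref{eq:Weyl} give
$$-r^2w'=Y+O(r^{-2}),\qquad Y=\int_r^{r_0}(18+o(1))\,w.$$
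In the variable $t=\log r$, this is a linear system for $(rw,Y)$ with a source $O(e^{-2t})$. Its limiting exponents $(1\pm\sqrt{73})/2$ lie on either side of $[-3,-2]$, and the solution is $O(e^{-3t})$. By the stability of exponential dichotomies, it is $O(e^{-2t})$. In other words,
$$w=r^{-3}v(\log r)\qquad\text{with $v$ and $\dot v$ bounded.}$$

Define $\phi(t)$ by $\pi\phi(\log r)=\vartheta_*+b/r-\int_r^{r_0}\sqrt\Phi$. Then $\dot\phi=v/(2\pi b)+O(e^t)$ and
\begin{equation}
\vartheta_k(r)=\pi\phi(\log r)-b/r-\pi\ell+\pi\delta_k+O_k(r).
\label{eq:phi}
\end{equation}
For $w=0$ one has $S(r)=b/r-\pi\lambda/2+o(1)$ at the origin. We expand $S$ to first order in $w$. Its relative size at the turning point is $1/\lambda$, so the error is $O(\lambda^{-1/2})$. With $\delta_k=O(1/\lambda)$ this gives
\begin{equation}
\theta_k=\Theta(t_k)-\frac{3\ell}2+O(\lambda^{-1/2}),\qquad t_k=\log\frac b\lambda,
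\label{eq:theta}
\end{equation}
where
$$\Theta(t)=\phi(t)+\int_0^1\Big(\frac1{\sqrt{1-x^2}}-1\Big)\dot\phi(t+\log x)\,\frac{dx}x.$$
Similarly, $T(r)/T(0)=\mathsf T(\lambda r/b)+O(\lambda^{-1/2})$, with $\mathsf T(x)=\frac4\pi\int_x^1y^2(1-y^2)^{-1/2}dy$ for $x\leq1$ and $\mathsf T(x)=0$ for $x>1$.

We group the angular momenta in pairs $\{2i,2i+1\}$. For $2i\leq be^{-t}<2i+2$, let $e(t)$ be the average of $e_k$ over the four corresponding channels, with weights $2|k|$. We set $e=0$ when $2i<\lambda_0$. Let $\psi$ be the $\frac12$-periodic function equal to $\frac14-\Theta$ on $(0,\frac12)$, with its graph completed by vertical segments at the jumps. By~\eqref{eq:theta} and the definition of $e_k$,
\begin{equation}
(\Theta(t),e(t))\text{ is at distance }O(e^{at})\text{ from the graph of }\psi.
\label{eq:graph}
\end{equation}
Equation~\eqref{eq:Weyl} becomes
\begin{equation}
-r^2w'-18\int_r^{r_0}w=\int_0^{b/r}4\lambda\,e\Big(\log\frac b\lambda\Big)\,\mathsf T\Big(\frac{\lambda r}b\Big)\,d\lambda+O(r^{-2+a}).
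\label{eq:linear}
\end{equation}
All these relations are convolutions in $t$, and we compute their symbols on $e^{st}$. Let $I(x)=\int_0^{\pi/2}\sin^x$. By~\eqref{eq:linear}, $v$ is obtained from $e$ by an exponentially decaying kernel with symbol
\begin{equation}
-\frac{16b^2\,I(4-s)}{\pi(12+5s-s^2)},
\label{eq:symbol_v}
\end{equation}
up to an error which is $O(e^{at})$ together with its derivative. The map $v\mapsto\dot\Theta$ has the symbol $sI(s-1)/(2\pi b)$. We therefore introduce
$$\Pi(s)=\frac4\pi I(s-1)I(4-s),\qquad\int_\R\cK(t)e^{-st}dt=\frac{18\,\Pi(s)}{12+5s-s^2}\quad(0<\Re s<5),$$
and $K=\cK'$. We have shown that
\begin{equation}
\boxed{\dot\Theta=-K\ast e+O(e^{at}).}
\label{eq:flow}
\end{equation}

\begin{lemma}[Properties of the kernel]\label{lem:kernel}
The functions $K$ and $\cK_1=\cK-\frac98\1_{(0,\infty)}$ decay exponentially. Moreover:
\begin{enumerate}
\item[(i)] $\|\cK_1\|_{L^1}<0.485$.
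\item[(ii)] $\widehat K(s)=\int Ke^{-st}dt$ satisfies $\Re\widehat K\geq c_0|\widehat K|^2>0$ on the imaginary axis.
\item[(iii)] The only zeros of $\mathfrak d(s)=12+5s-s^2-18\,\Pi(s)$ with $0\leq\Re s<5$ are $2$ and $3$, and they are simple.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_n=4^{-n}\binom{2n}n$, so that $I(s-1)=\sum_{n\geq0}w_n/(s+2n)$ and $I(2n)=\pi w_n/2$. Partial fractions give
$$\Pi(s)=\sum_{n\geq0}d_n\Big(\frac1{s+2n}+\frac1{5-s+2n}\Big),\qquad d_n=2w_nw_{n+2}.$$
In particular $d_0=3/4$, $d_1=5/16$ and $d_2=105/512$. With $\zeta=(s-5/2)^2$,
$$\mathfrak d=\frac{73}4-\zeta-18\sum_n\frac{(5+4n)d_n}{(5/2+2n)^2-\zeta}.$$
This function of $\zeta$ has no non-real zero and it is strictly decreasing for $\zeta<25/4$. It vanishes at $\zeta=1/4$ because $\Pi(2)=1$. This proves (iii).

Let $\omega=\sqrt{73}/2$ and $\sigma=\omega-5/2\simeq1.772$. The same expansion shows that $e^{-5t/2}\cK$ is the convolution of $9e^{-\omega|t|}/\omega$ with $\sum_nd_ne^{-(5/2+2n)|t|}$. Hence $\cK>0$, the stated decay holds, and for $t>0$
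$$e^{\sigma t}\cK_1(t)=\cK(0)-\frac98+\sum_{n\geq1}\frac{18d_n}{4n^2+10n-12}\big(1-e^{-(2n-\sigma)t}\big).$$
Wallis' inequality gives $d_n\geq2/(\pi(n+3/2))$, and therefore
$$\cK(0)=\frac{18}\omega\sum_n\frac{d_n}{\omega+5/2+2n}\geq\frac{18}\omega\Big(\frac3{28}+\frac5{144}+\frac1{2\pi}\Big(\frac27+\frac29\Big)\Big)>\frac98-\frac15.$$
The function $e^{\sigma t}\cK_1$ is increasing and concave for $t>0$. At $t=1/4$, the terms $n=1,2$ exceed $0.155$ and $0.065$, so it is positive there. The negative part of $\cK_1$ thus has integral at most $1/40$. On the other hand,
$$\widehat K(s)=\frac{36}{12+5s-s^2}\;\frac{\Gamma(1+\frac s2)\,\Gamma(\frac52-\frac s2)}{\Gamma(\frac12+\frac s2)\,\Gamma(3-\frac s2)}$$
gives $\int\cK_1=\widehat K'(0)=\frac98(2\log2-1)<0.435$. This proves (i).

For $\xi>0$, the product formula for $\Gamma$ gives $\arg\widehat K(i\xi)=A_1+A_5-\arg(12+\xi^2+5i\xi)$, where $A_M=\sum_{m\geq M}(-1)^{m-M}\arctan(\xi/m)$. Since $m\mapsto\arctan(\xi/m)$ is convex and decreasing, $0\leq A_1\leq\pi/4$ and $0\leq A_5\leq\frac12\arctan(\xi/4)$. Also $0\leq\arg(12+\xi^2+5i\xi)\leq\pi/4$. Hence $\cos\arg\widehat K(i\xi)\geq c_0/(1+\xi)$. As $0<|\widehat K(i\xi)|\leq C(1+\xi)^{-2}$, we get (ii).
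\end{proof}

\subsection{Behavior of the phase at the nucleus}

The first consequence is that $\Theta$ cannot move from a jump of $\psi$ to a zero of $\psi$. Let $\eps_0=10^{-3}$.

\begin{lemma}[Barrier]\label{lem:barrier}
There is a $t_0$ such that, for all $t<t'\leq t_0$ and $i\in\Z$,
\begin{align*}
\Theta(t)\leq\tfrac i2+\eps_0&\ \Longrightarrow\ \Theta(t')<\tfrac i2+\tfrac14-\eps_0,\\
\Theta(t)\geq\tfrac i2-\eps_0&\ \Longrightarrow\ \Theta(t')>\tfrac i2-\tfrac14+\eps_0.
\end{align*}
In particular, the oscillation of $\Theta$ on $(-\infty,t_0]$ is bounded.
\end{lemma}

\begin{proof}
Equation~\eqref{eq:flow} can be written
\begin{equation}
\frac{d}{dt}\big(\Theta+\cK_1\ast e\big)=-\frac98e+O(e^{at}).
\label{eq:flow2}
\end{equation}
If the first implication fails, then $\Theta$ crosses $[\frac i2+\eps_0,\frac i2+\frac14-\eps_0]$ upwards on some interval. There $e\geq0$, by~\eqref{eq:graph}. Since $|e|\leq1/4+O(e^{at})$, the increase of $\Theta$ on this interval is at most $\frac12\|\cK_1\|_{L^1}+O(e^{at_0})$. For $t_0$ very negative this is less than $\frac14-2\eps_0$, a contradiction. The second implication is symmetric.
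\end{proof}

\begin{proposition}[Convergence to an equilibrium]\label{prop:equilibrium}
As $t\to-\infty$, we have $v\to0$, and both $\Theta$ and $\phi$ converge to some $\tau\in\frac14\Z$. If $\tau\notin\frac12\Z$, then $\Theta-\tau$ and $v$ are $O(e^{at})$.
\end{proposition}

\begin{proof}
Assume first that $\Theta$ stays at distance larger than $\eps_0$ from $\frac12\Z$ near $-\infty$. Let $\tau$ be the zero of $\psi$ in the corresponding interval, and $y=\Theta-\tau$. Then $e=-y+O(e^{at})$ and $\dot y-K\ast y=O(e^{at})$. The symbol $s-\widehat K(s)=s\,\mathfrak d(s)/(12+5s-s^2)$ has no zero in the strip $0\leq\Re s\leq a$, by Lemma~\ref{lem:kernel}. Since $y$ is bounded, we conclude that $y=O(e^{at})$. The same then holds for $e$ and $v$.

In the opposite case, Lemma~\ref{lem:barrier} provides $\tau\in\frac12\Z$ such that $|\Theta-\tau|\leq\frac14-\eps_0$ on $(-\infty,t_0]$. Translate $(\Theta,e)$ by any sequence tending to $-\infty$ and pass to the limit, locally uniformly for $\Theta$ and weakly for $e$. We obtain a solution on $\R$ of
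$$\dot\Theta=-K\ast e,\qquad e\in\psi(\Theta),\qquad|\Theta-\tau|\leq\tfrac14-\eps_0.$$
We claim that $\Theta=\tau$ and $e=0$. The argument is that of Popov's stability criterion in control theory~\cite{Popov}. Let $\Psi$ be a primitive of $\psi$, which is periodic, and let $e_R=e\1_{[-R,R]}$. The chain rule gives
\begin{equation}
\langle e_R,K\ast e_R\rangle=\Psi(\Theta(-R))-\Psi(\Theta(R))-\langle e_R,K\ast(e-e_R)\rangle.
\label{eq:Popov}
\end{equation}
The right side is bounded. By Lemma~\ref{lem:kernel}(ii), the left side is at least $c_0\|K\ast e_R\|_{L^2}^2$. So $\dot\Theta\in L^2(\R)$. Any limit of translates at $\pm\infty$ therefore has $\Theta$ constant and $K\ast e=0$. Since $\widehat K$ does not vanish on the imaginary axis, Wiener's theorem gives $e=0$ for such a limit. Then $0\in\psi(\Theta)$, which forces $\Theta=\tau$. Thus $\Theta(\pm R)\to\tau$, and the translates $e(\cdot\pm R)$ tend weakly to $0$. The right side of~\eqref{eq:Popov} now tends to $0$, hence $\dot\Theta\equiv0$ and the claim follows.

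Going back to the atom, we have proved that $\Theta\to\tau$ and that the translates of $e$ tend weakly to $0$. By~\eqref{eq:symbol_v}, $v\to0$. In both cases $\phi-\Theta\to0$.
\end{proof}

Together with Proposition~\ref{prop:limit} and~\eqref{eq:phi}, this proves Theorem~\ref{thm:phase}, except for the fact that the four phases occur. This is shown at the end of Section~\ref{sec:periodic}.

\section{Uniqueness of infinite atoms with a closed core}\label{sec:unique}

Fix $\tau=1/4+\epsilon/2$ and let $\overline N_k=\lfloor\tau-3\ell/2\rfloor$. If an element of $\cM$ satisfies $\Theta\to\tau$, then $N_k=\overline N_k$ for large $|k|$, by~\eqref{eq:theta}. We call the finite sum
$$Q=\sum_k2|k|(N_k-\overline N_k)$$
its \emph{valence}.

\begin{proposition}[The valence determines the atom]\label{prop:unique}
Two elements of $\cM$ with $\Theta\to\tau$ have the same potential if and only if they have the same valence.
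\end{proposition}

Let $\Phi_0,\Phi_1$ be the two potentials. In this section $w=\Phi_1-\Phi_0$, which is $O(r^{-3+a})$ at the origin by Proposition~\ref{prop:equilibrium}. We write $\delta\nu_k$, $\delta N_k$, $\delta Q$ and $\delta\mu$ for the other differences. For $h\in[0,1]$, let $H_{k,h}$ be the operator with potential $\Phi_0+hw$ and boundary condition~\eqref{eq:bc}. Lemma~\ref{lem:WKB} applies to it, with $\theta_k=\tau-3\ell/2+o(1)$.

For large $|k|$, $H_{k,h}$ thus has no eigenvalue in $[-2c_0\lambda^3,0]$, and we set $\mathsf E_k=-c_0\lambda^3$. For fixed $k$, the same WKB analysis applies as $E\to-\infty$, with a turning point near $\sqrt b|E|^{-1/4}$. It shows that the eigenvalue and the normalized eigenfunction of label $-n$ satisfy, uniformly in $h$,
\begin{equation}
E_{-n}=-C\big(n+C_k+o(1)\big)^4,\qquad\|r^{-q}u_{-n}\|\leq C_{k,q}\,n^q\quad(0\leq q<3/2).
\label{eq:deep}
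\end{equation}
For each of the finitely many remaining $k$, we can therefore choose an energy $\mathsf E_k$ below both Fermi levels which lies in a spectral gap for all $h$.

\subsection{The linear response of closed shells}

Let $P_{k,h}=\1(H_{k,h}<\mathsf E_k)$. It equals $\frac12-\frac1{2\pi}\int_\R G\,d\eta$, where $G$ is the resolvent at $z=\mathsf E_k+i\eta$. The kernel of $G$ is $f_-(y)f_+(y')/\cW$ for $y<y'$, with $\cW$ the Wronskian, and $\partial_hG=GwG$. The part of $w$ located in $(r,\infty)$ is bounded, and its contribution to $\partial_hP_{k,h}$ is off-diagonal and traceless. For this part we may thus replace $\1_{(r,\infty)}$ by $-\1_{(0,r)}$ in the trace. This gives $\tr\1_{(r,\infty)}(P_{k,1}-P_{k,0})=R_k[w](r)$, where
\begin{equation}
R_k[\varphi](r)=\int_0^1dh\int_\R\frac{d\eta}{2\pi\cW^2}\Big(\int_0^rf_-^2\int_r^\infty\varphi f_+^2-\int_0^r\varphi f_-^2\int_r^\infty f_+^2\Big).
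\label{eq:response}
\end{equation}
Only finitely many occupied states lie above the energies $\mathsf E_k$, and each has mass $O(r^3)$ in $(0,r)$. Hence $\delta\nu_k-\delta N_k=R_k[w]+O(r^3)$, with no error term for large $|k|$. By~\eqref{eq:Newton},
\begin{equation}
-r^2w'=\delta Q+\sum_k2|k|R_k[w](r)+O(r^3).
\label{eq:Gauss}
\end{equation}
This already shows that $w=0$ implies $\delta Q=0$.

\begin{lemma}[Linear response]\label{lem:response}
Let $0<q<3$ and $|\varphi|\leq r^{-q}$. For small $r$,
\begin{equation}
|R_k[\varphi](r)|\leq Cr^{3-q}\,\frac{1+|\log\lambda r|}{1+(\lambda r)^{10}},\qquad\sum_k|k|\,|R_k[\varphi](r)|\leq Cr^{1-q}.
\label{eq:resp_bound}
\end{equation}
Suppose that $r\to0$ and $\lambda r/b\to x\notin\{0,1\}$, along a family of functions with $|\varphi(y)|+y|\varphi'(y)|\leq C\big((y/r)^{-q}+(y/r)^{-q'}\big)$, where $q,q'\in(0,3)$. Then
\begin{equation}
R_k[\varphi](r)=\frac1\pi\int_{r<y<b/\lambda}\frac{\varphi-\langle\varphi\rangle_\lambda}{2p_0}\,dy+o(r^3).
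\label{eq:resp_limit}
\end{equation}
Here $p_0=(b^2y^{-4}-\lambda^2y^{-2})^{1/2}$, and $\langle\varphi\rangle_\lambda$ is the average of $\varphi$ on $(0,b/\lambda)$ with the weight $1/p_0$.
\end{lemma}

\begin{proof}
Let $y_\eta=c_0(\lambda^3+|\eta|)^{-1/3}$. For every $y$, the operator $\1_{(y,\infty)}G\1_{(0,y)}$ has rank one, so that
\begin{equation}
|\cW|^{-2}\int_0^y|f_-|^2\int_y^\infty|f_+|^2\leq\|G\|^2\leq Cy_\eta^6.
\label{eq:rank_one}
\end{equation}
On $(0,2y_\eta]$ the Liouville-Green phase has a bounded imaginary part, and the amplitude is comparable to $y$. Every solution thus satisfies $|f(y)|^2\leq Cy^2y_\eta^{-3}\int_J|f|^2$ there, for both $J=(0,y_\eta)$ and $J=(y_\eta,2y_\eta)$. We insert this in~\eqref{eq:response} and use~\eqref{eq:rank_one} at $y=\max(r,y_\eta)$. The integrand is bounded by $Cr^{3-q}y_\eta^3$ if $r\leq y_\eta$, and by $Cy_\eta^{6-q}$ otherwise. Integrating over $\eta$ gives~\eqref{eq:resp_bound} for bounded $\lambda r$.

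Now let $r\geq(1+3\eps)r_\lambda$, and split $\varphi$ at $r_1=(1+\eps)r_\lambda$. For the part on $(0,r_1)$, the previous bound gains the factor $(r_1/r)^{c_0\lambda\sqrt\eps}$, by~\eqref{eq:decay}. The part $\varphi_1$ on $(r_1,\infty)$ is bounded. As the gap has size $\lambda^3$, it contributes at most
$$C\lambda^{-3}\sup_h\|\1_{(r,\infty)}P_{k,h}\|_{\mathfrak S^2}\|\varphi_1P_{k,h}\|_{\mathfrak S^2}\leq\lambda^C(r_1/r)^{c_0\lambda\sqrt\eps},$$
by Lemma~\ref{lem:local} and~\eqref{eq:decay}. This completes the proof of~\eqref{eq:resp_bound}, and gives~\eqref{eq:resp_limit} for $x>1$.

For $x<1$, the same bounds allow us to restrict~\eqref{eq:response} to $|\eta|\leq M\lambda^3$. There Lemma~\ref{lem:WKB} gives $\cW=\sin(\pi\theta_k+zT(0))+o(1)$, and $f_\pm^2$ can be replaced in the integrals by its average $1/(2p)$. Since $\int_\R\sin^{-2}(\alpha+i\eta T)\,d\eta=2/T$ for real $\alpha\notin\pi\Z$, we obtain~\eqref{eq:resp_limit}.
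\end{proof}

\subsection{Proof of Proposition~\ref{prop:unique}}

We assume that $\delta Q=0$ and show that $w=0$.

\subsubsection*{$\bullet$ The difference has finite energy}
Let $q=1/4$ and fix $q'\in(3-a,3)$. We claim that $|w|\leq Cr^{-q}$. Let $M_\eps$ be the smallest constant such that $|w|\leq M_\eps(r^{-q}+\eps r^{-q'})$ on $(0,\infty)$. It is finite for $\eps>0$. If $M_\eps\to\infty$ as $\eps\to0$, then this inequality is saturated up to a factor 2 at some points $r_\eps\to0$. The functions $w(r_\eps\,\cdot)/w(r_\eps)$ are bounded by $2(r^{-q}+r^{-q'})$. They are locally equi-Lipschitz by~\eqref{eq:Gauss} and~\eqref{eq:resp_bound}. By Lemma~\ref{lem:response} and dominated convergence, a subsequence converges to a solution of
$$-r^2w_*'=\int_0^{b/r}\frac{4\lambda}\pi\int_r^{b/\lambda}\frac{w_*-\langle w_*\rangle_\lambda}{2p_0}\,dy\,d\lambda,\qquad w_*(1)=1.$$
This is a convolution equation in $\log r$. On the function $r^{s-3}$, the right side equals $18(1-\Pi(s))r^{s-2}/(2-s)$. The symbol of the equation is therefore $\mathfrak d(s)/(s-2)$. By Lemma~\ref{lem:kernel}(iii), it has no zero in the strip $0<\Re s<3$, and its inverse is bounded on closed substrips. The exponents $3-q'$ and $3-q$ both lie in this strip, so the Mellin transform gives $w_*=0$. This contradiction proves the claim. By~\eqref{eq:resp_bound}, we now have
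\begin{equation}
r^2|w'|\leq\sum_k2|k|\,|\delta\nu_k-\delta N_k|\leq Cr^{3/4}.
\label{eq:finite_energy}
\end{equation}

\subsubsection*{$\bullet$ Monotonicity in each channel}
Let $\delta\sigma_k=-\delta\nu_k'$ and $\tilde w=w+\delta\mu$. We claim that
\begin{equation}
\int_0^\infty\tilde w\,\delta\sigma_k\geq0.
\label{eq:monotone}
\end{equation}
This is the usual variational inequality for Fermi projections, but the infinitely many deep levels require a truncation. We drop the index $k$. The operators $H_0-\mu_0$ and $H_1-\mu_1$ have the same domain, and their difference is $\tilde w$. Let $P^M_h$ project on the levels of $H_h$ with label at most $-M$. For $h=0,1$ the operator $\gamma_h^M=\gamma_h-P_h^M$ has finite rank, and it is a function $F_h$ of $H_h-\mu_h$. With $\Pi_0,\Pi_1$ the spectral measures of $H_0-\mu_0$ and $H_1-\mu_1$,
$$\tr\tilde w(\gamma_1^M-\gamma_0^M)=\iint(x-y)\big(F_1(y)-F_0(x)\big)\,\tr\big(\Pi_0(dx)\Pi_1(dy)\big).$$
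The integrand is non-negative, unless exactly one of $x,y$ is a removed level. If its label is $-n$, then $|x-y|\geq c_0n^3$ by~\eqref{eq:deep}, and $(x-y)$ times the overlap of the two states is a matrix element of $\tilde w$. The negative part is thus at most
$$C\sum_{n\geq M}n^{-3}\sup_h\|\tilde wu_{-n}\|^2\leq C\sum_{n\geq M}n^{2q-3}\underset{M\to\infty}\longrightarrow0.$$
By first order perturbation theory in $h$, the same sum bounds the difference of the densities of $P_1^M$ and $P_0^M$ in $L^1((1+r^{-q})\,dr)$. This proves~\eqref{eq:monotone}.

\subsubsection*{$\bullet$ Conclusion}
We have $\int\delta\sigma_k=\delta N_k$ and, after an integration by parts, $\int w\,\delta\sigma_k=\int w'(\delta\nu_k-\delta N_k)$. We sum~\eqref{eq:monotone} over the channels, which is allowed by~\eqref{eq:finite_energy} and~\eqref{eq:apriori}. Using $\delta Q=0$ and~\eqref{eq:Newton}, we get
$$0\leq\int_0^\infty w'\sum_k2|k|\,\delta\nu_k=-\int_0^\infty r^2|w'|^2\,dr.$$
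Since $w$ vanishes at infinity, $w=0$.\qed

\section{Proof of Theorem~\ref{thm:periodic}}\label{sec:periodic}

We keep $\tau=1/4+\epsilon/2$ and $\overline N_k$ as in the previous section. For any element of $\cM$ we define
$$Q_L=\sum_{k:\ \ell\leq L}2|k|(N_k-\overline N_k).$$

\subsubsection*{$\bullet$ Finitely many channels detect a closed core}
Fix $t_1<t_0$, and take $L$ so large that $\ell\leq L$ whenever $t_k\geq t_1$. One of the following three cases occurs.

\smallskip
\emph{Case 1: $|\Theta-\tau|<\frac14-\eps_0$ on $(-\infty,t_1]$.} Then $\Theta\to\tau$ by Proposition~\ref{prop:equilibrium}, and $N_k=\overline N_k$ for $t_k\leq t_1$ by~\eqref{eq:theta}. The atom has a closed core, and $Q_L$ is its valence.

\smallskip
\emph{Case 2: $\Theta(t')\geq\tau+\frac14-\eps_0$ for some $t'\leq t_1$.} By Lemma~\ref{lem:barrier}, $\Theta>\tau+\eps_0$ on $[t',t_0]$ and $\Theta>\tau-\frac14+\eps_0$ on $(-\infty,t']$. Hence $N_k\geq\overline N_k$ whenever $t_k\leq t_0$. The finitely many other channels have $N_k-\overline N_k\geq-C$. The average of $N_k-\overline N_k$ over a pair of angular momenta is $e+\Theta-\tau+O(e^{at})$. Moreover $\int_{t_1}^{t_0}e$ is bounded, by~\eqref{eq:flow2} and Lemma~\ref{lem:barrier}. Keeping only the channels with $t_k\in[t_1,t_0]$, and bounding their multiplicities from below, we find
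$$Q_L\geq c_0(t_0-t_1)-C.$$

\emph{Case 3: $\Theta(t')\leq\tau-\frac14+\eps_0$ for some $t'\leq t_1$.} In the same way, $Q_L\leq-c_0(t_0-t_1)+C$.

\smallskip
Given $Q$, we choose $t_1$ such that $c_0(t_0-t_1)-C>|Q|$. For all large $L$, any element of $\cM$ with $Q_L=Q$ then falls in Case 1. By Proposition~\ref{prop:unique}, there is at most one such infinite atom. We call it $\Phi_{\epsilon,Q}$.

\subsubsection*{$\bullet$ Proof of (i)}
Let $m_j=(j-\epsilon)/2$. For $j\geq3L$ and $\ell\leq L$ we have $N_k^j-m_j=\overline N_k$. Since $Q_{j,L}(\gamma_j)$ is bounded, the charges tend to infinity and $\vartheta_*-\pi m_j$ is bounded, by Proposition~\ref{prop:limit}. Every subsequence thus has a limit point in $\cM$, which satisfies $Q_L=Q$. This limit is $\Phi_{\epsilon,Q}$, so the whole sequence converges. As $\vartheta_*\sim\pi DZ^{1/3}$, we also get $Z_j\sim\overline Z:=(j/2D)^3$.

\subsubsection*{$\bullet$ Proof of (ii)}
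We treat the charge as an unknown in a fixed point problem. Let $X$ be the set of triples $(Z,\xi,\mathsf n)$, where $Z\in[\overline Z/2,2\overline Z]$, $\mathsf n\in[0,2\overline Z]$, and $\xi:(0,\infty)\to[0,1]$ is convex and non-increasing. With the topology of local uniform convergence for $\xi$, this is a compact convex set.

For $\Phi=Z\xi/r$, consider the shell-wise constant states $\gamma$ which satisfy the first line of~\eqref{eq:SCF} for some $\mu\leq0$, with $\tr\gamma\leq Z$ and with equality if $\mu<0$. They form a non-empty convex set. Let $\mathsf n_j=Q+\sum_{\ell\leq L}2|k|N_k^j$. We map $(Z,\xi,\mathsf n)$ to the set of all triples
$$\Big(\big[Z-\mathsf n+\mathsf n_j\big],\quad1-\frac rZ\,\rho_\gamma\ast\frac1{|x|},\quad\tr\big(\1(\ell\leq L)\,\1(|x|\leq j)\,\gamma\big)\Big),$$
where $[\,\cdot\,]$ is the projection on $[\overline Z/2,2\overline Z]$. This correspondence has a closed graph. Indeed, $D_\Phi$ depends continuously on $(Z,\xi)$ in the norm resolvent sense, by Nenciu's formula, and~\eqref{eq:core} makes the densities compact in $L^1_{\rm loc}(\R^3)$. Mass lost at infinity affects none of the three components. The Kakutani-Fan-Glicksberg theorem~\cite{Glicksberg} provides a fixed point.

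At this fixed point $\tr\gamma=Z$. Otherwise we would have $\mu=0$ and $\Phi\geq(Z-\tr\gamma)/r$, hence infinitely many filled levels. So $\gamma$ is an atom. (With $Z$ frozen, the same argument gives an atom for every $Z$.) By Proposition~\ref{prop:limit}, $N_k=DZ^{1/3}(1+o(1))$ for $\ell\leq L$. For large $j$, this gives $\mathsf n<\mathsf n_j$ if $Z=\overline Z/2$ and $\mathsf n>\mathsf n_j$ if $Z=2\overline Z$. Neither end point can thus be fixed, and we conclude that $\mathsf n=\mathsf n_j$. By~\eqref{eq:apriori}, this means that $Q_{j,L}(\gamma)=Q+O(1/j)$. This proves (ii), and in particular the existence of $\Phi_{\epsilon,Q}$.

\subsubsection*{$\bullet$ Proof of (iii)}
After a shift of the labels, an infinite atom with a closed core satisfies $\Theta\to1/4$ or $\Theta\to3/4$, and it has a finite valence. So (iii) follows from Proposition~\ref{prop:unique}. This concludes the proof of Theorem~\ref{thm:periodic}.\qed

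\subsubsection*{$\bullet$ End of the proof of Theorem~\ref{thm:phase}}
We have obtained the phases $1/4$ and $3/4$. Consider now $\Phi_{\epsilon,Q}$ with $Q\to+\infty$. By Lemma~\ref{lem:barrier}, $|\Theta-\tau|<\frac12-\eps_0$ on $(-\infty,t_0]$. For fixed $t_1$, Cases 1 and 3 give an upper bound on $Q$. Hence Case 2 holds for large $Q$, and $\Theta>\tau+\eps_0$ on $[t_1,t_0]$. Any limit point in $\cM$ therefore satisfies
$$\tau+\eps_0\leq\Theta\leq\tau+\tfrac12-\eps_0\qquad\text{on }(-\infty,t_0].$$
By Proposition~\ref{prop:equilibrium}, its phase is $\tau+1/4$. For $\epsilon=0$ and $\epsilon=1$, this gives the phases $1/2$ and $0$ modulo 1.\qed

\end{document}
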